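\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}

\title{Classification of Quantum Homogeneous Spaces of Maximal Rank\\ via Highest Weight Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

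\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a connected reductive subgroup of maximal rank in a simply connected complex semi-simple group $G$, and let $q$ not be a root of unity. We classify the semi-simple module categories over finite-dimensional $U_q(\g)$-modules that have the fusion rules of equivariant vector bundles on $G/K$. Each of them consists of direct sums of irreducible highest weight modules over $U_q(\g)$ or over a degeneration of it. They are parameterized by an explicit subset of the toric variety of Weyl chambers. In particular, every semi-simple conjugacy class is quantized along with its vector bundles, and all its quantizations are found.

\medskip\noindent
{\it Key words:} highest weight modules; tensor product; module categories; quantum conjugacy classes

\noindent
{\it Mathematics Subject Classification:} 17B10; 17B37
\end{abstract}

\section{Introduction}

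Consider a simply connected complex semi-simple group $G$ and a connected reductive subgroup $K$ of maximal rank. The spaces $G/K$ include all semi-simple conjugacy classes and coadjoint orbits. Equivariant vector bundles on $G/K$ form a semi-simple category, on which representations of $G$ act by tensor multiplication. To quantize $G/K$ along with its vector bundles is to find a semi-simple module category with the same fusion rules over finite-dimensional representations of $U_q(\g)$. The quantized function algebra is then the algebra of internal endomorphisms of the trivial bundle, cf.~\cite{O}. Which spaces can be quantized, and in how many ways? We answer both questions for all $G$ and $K$ and for every complex $q$ that is not a root of unity.

The known constructions rest on complete reducibility of tensor products of highest weight modules. For a Levi subgroup $K$ they employ parabolic Verma modules \cite{DM,EEM}; the relevant Poisson brackets are described in \cite{DGS}. Mudrov found a general criterion of complete reducibility \cite{M1} and applied it to all semi-simple conjugacy classes of the classical groups, for generic $q$ \cite{M2}. Hoshino \cite{H1} extended the parabolic construction to the boundary of a toric variety, by means of degenerate quantum groups like those of \cite{DC}. Much less is known in the converse direction. Etingof and Ostrik treated $SL(2)$ \cite{EO}, and Hoshino \cite{H2} obtained the classification when $G=SL(n)$ and $K$ is the maximal torus. The latter case is related to the classification of dynamical R-matrices of Hecke type \cite{EV}. We are not aware of such a result for general $G$, even for the torus.

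We prove that every quantization of $G/K$ is a category of highest weight modules. The quantizations are in bijection with multiplicative functions $t$ on the roots of $G$, with the values $0$ and $\infty$ allowed, such that
\[
t(\beta)=1\ \text{ for the roots of } K,\qquad
t(\beta)\notin q^{2(\rho_K,\beta)+(\beta,\beta)\Z}\ \text{ for the other roots},
\]
see Theorem~\ref{main}. Only the fusion rules are prescribed. The category is not supposed to be a formal deformation or to carry a braiding.

A singular vector in $V\otimes Z$ is determined by its leading coefficient in $Z$, and every weight vector of $Z$ is such a coefficient once the highest weight of $V$ is large. We read this parametrization, which underlies \cite{M1}, backwards: it defines weight spaces for the objects of an abstract module category. The idea of recovering a quantum group action from a limit over large highest weights is due to Kazhdan and Lusztig \cite{KL}, see also \cite{NT}. In our setting the positive generators always act, while the negative generators are obtained only for a suitable system of positive roots. We find that system by comparing $6j$-symbols attached to parallel edges of a weight polytope.

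As an application, we quantize vector bundles on the semi-simple conjugacy classes of all groups, exceptional ones included, with no genericity assumption on $q$. If $K$ is semi-simple, then $G/K$ has finitely many quantizations. An even sphere of dimension at least four has exactly one, and $F_4/Spin(8)$ has none.

\section{Preliminaries}\label{prelim}

Fix a maximal torus $T\subset K$. Let $\R\supset\R^+\supset\Pi^+$ be the sets of all, positive and simple roots of $G$, let $W$ be the Weyl group and $\rho$ the half-sum of positive roots. The invariant inner product is normalized by $(\alpha,\alpha)=2$ for the short roots of each simple factor. Denote by $P$ the weight lattice, by $P^+$ the set of dominant weights, and put $\Gamma_+=\Z_+\Pi^+$. We write $\mu\preceq\lambda$ if $\lambda-\mu\in\Gamma_+$. The Kostant partition function is denoted by $\p$.

The number $q\in\C^\times$ is not a root of unity, and $q_\beta=q^{(\beta,\beta)/2}$. We use the conventions of \cite{M1} for $U_q(\g)$ and refer to \cite{J2} for standard facts. Thus $[e_\alpha,f_\beta]=\delta_{\alpha,\beta}\frac{q^{h_\alpha}-q^{-h_\alpha}}{q-q^{-1}}$ and
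\begin{gather}\label{coproduct}
\Delta(e_\alpha)=e_\alpha\otimes q^{h_\alpha}+1\otimes e_\alpha,\qquad
\Delta(f_\alpha)=f_\alpha\otimes 1+q^{-h_\alpha}\otimes f_\alpha
\end{gather}
for $\alpha,\beta\in\Pi^+$. The subalgebras $U_q(\g_+)$ and $U_q(\g_-)$ are generated by the $e_\alpha$ and the $f_\alpha$. All modules are graded by $P$, and $q^{h_\alpha}$ acts on the weight space $N[\mu]$ by $q^{(\mu,\alpha)}$.

Let $\cC$ be the category of finite-dimensional $U_q(\g)$-modules. For $\nu\in P^+$ let $V_\nu\in\cC$ be the irreducible module with highest vector $v_\nu$, and $v_\nu^*\in V_\nu^*$ the dual lowest vector. The dual is chosen so that the evaluation $V^*\otimes V\to\C$ is a morphism. Denote by $j\colon V_{\nu'+\nu}\to V_{\nu'}\otimes V_\nu$ the embedding $v_{\nu'+\nu}\mapsto v_{\nu'}\otimes v_\nu$. We say that $\nu$ is \emph{large} if all $(\nu,\alpha)$, $\alpha\in\Pi^+$, are sufficiently big. For instance, $\dim V_\nu[\nu-\gamma]=\p(\gamma)$ for fixed $\gamma$ and large $\nu$.

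A \emph{Borel module} is a $P$-graded $U_q(\g_+)$-module. The one-dimensional Borel module of weight $\lambda$ is denoted by $\C_\lambda$. A weight vector is singular if all $e_\alpha$ kill it. The \emph{leading coefficient} of $u\in V_\nu\otimes N$ is $(v_\nu^*\otimes1)u\in N$. The following is standard, cf.~\cite[Section~3]{M1}.

\begin{Lemma}\label{leading}\quad
\begin{enumerate}\itemsep=0pt
\item[$i)$] The Borel module $V_\nu^*\otimes\C_{\mu+\nu}$ is generated by the vector $m=v_\nu^*\otimes1$ of weight $\mu$, with defining relations $e_\alpha^{(\nu,\alpha^\vee)+1}m=0$. For any Borel module $N$, a singular vector of $V_\nu\otimes N$ is determined by its leading coefficient.
\item[$ii)$] For $V\in\cC$ and large $\nu$, the space $V^*$ is spanned by the functionals $v\mapsto v_{\nu'}^*\bigl(\psi(v_\nu\otimes v)\bigr)$, where $\psi$ runs over the morphisms $V_\nu\otimes V\to V_{\nu'}$, $\nu'\in P^+$.
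\end{enumerate}
\end{Lemma}

\begin{proof}
The annihilator of $v_\nu$ in $U_q(\g_-)$ is generated by the $f_\alpha^{(\nu,\alpha^\vee)+1}$, and similarly for $v^*_\nu$. Singular vectors of weight $\mu+\nu$ in $V_\nu\otimes N$ are the same as homomorphisms $V_\nu^*\otimes\C_{\mu+\nu}\to N$, whence~(i). The $v_{\nu'}^*\psi$ span the functionals on $V_\nu\otimes V$ that vanish on the images of all $f_\alpha$. Those of a given weight are, up to a weight shift, the $U_q(\g_-)$-homomorphisms from $V_\nu$ to the dual of $V$. For large $\nu$ any weight vector can serve as the image of $v_\nu$, whence (ii).
\end{proof}

Let $\R_K$ be the root system of $K$ and $\R_K^+=\R_K\cap\R^+$. Denote by $W_K$, $\rho_K$ and $P_K^+\subset P$ its Weyl group, half-sum of positive roots and set of dominant weights. Put $w\cdot\lambda=w(\lambda+\rho_K)-\rho_K$ for $w\in W_K$.

\begin{Definition}
A \emph{category of type $G/K$} is a $\C$-linear semi-simple left module category $\cM$ over $\cC$ whose objects are finite sums of pairwise non-isomorphic simple objects $X_\lambda$, $\lambda\in P_K^+$, such that
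\begin{gather}\label{fusion}
\dim\Hom(X_{\lambda'},V\otimes X_\lambda)=\sum_{w\in W_K}(-1)^w\dim V[\lambda'-w\cdot\lambda],\qquad V\in\cC.
\end{gather}
Two such categories are \emph{equivalent} if there is an equivalence of module categories between them that preserves the labels $\lambda$.
\end{Definition}

By the Weyl character formula, \eqref{fusion} is the rule for multiplying representations of $K$ by representations of $G$. Associativity constraints will be suppressed. Observe that $V_\nu\otimes X_\lambda$ contains $X_{\lambda+\nu}$ once, and all its summands $X_{\lambda'}$ satisfy $\lambda'\preceq\lambda+\nu$.

We say that $\lambda$ is \emph{deep} if $(\lambda,\beta)$ is sufficiently big for all $\beta\in\R_K^+$. The bound may depend on the finitely many modules and weights that have been fixed beforehand. For deep $\lambda$ we have
\begin{gather}\label{deep}
\dim\Hom(X_{\lambda+\mu},V\otimes X_\lambda)=\dim V[\mu].
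\end{gather}

Next we describe the parameters. Let $\R_0$ and $\R_1$ be the sets of roots of the Levi factor and of the unipotent radical of a parabolic subgroup containing $T$. Take a character $\Z\R_0\to\C^\times$, restrict it to $\R_0$, and extend it by $0$ on $\R_1$ and by $\infty$ on $-\R_1$. The functions $t\colon\R\to\C\cup\{\infty\}$ so obtained will be called \emph{multiplicative}. They are the points of the toric variety of Weyl chambers, cf.~\cite{BB}. Those finite on $\Pi^+$ form the chart $\C^{\Pi^+}$, where $t(\sum n_\alpha\alpha)=\prod t(\alpha)^{n_\alpha}$ on positive roots.

\begin{Definition}
The set $\cT_K$ consists of the multiplicative functions $t$ such that
\begin{gather}\label{regular}
t(\beta)=1\ \text{ for }\beta\in\R_K,\qquad
t(\beta)\notin q^{2(\rho_K,\beta)+(\beta,\beta)\Z}\ \text{ for }\beta\in\R\setminus\R_K.
\end{gather}
\end{Definition}

Call $w\in W$ \emph{adapted} if $\R_K^+\subset w\R^+$. Weight multiplicities in $\cC$ are $W$-invariant. Hence, for adapted $w$, the labelling $\lambda\mapsto X_{w\lambda}$ turns $\cM$ into a category $\cM^w$ of type $G/w^{-1}Kw$. Likewise, $t\mapsto t\circ w$ identifies $\cT_K$ with $\cT_{w^{-1}Kw}$. For $t\in\cT_K$ we have $\R_K\subset\R_0$, so some positive system contains $\R_K^+\cup\R_1$. Thus $t\circ w$ is finite on $\R^+$ for some adapted $w$.

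\section{Module categories of highest weight modules}\label{existence}

Let $\chi\in\C^{\Pi^+}$. By a \emph{$\chi$-module} we mean a $P$-graded space with graded actions of $U_q(\g_+)$ and $U_q(\g_-)$ on which the operators
\begin{gather}\label{defect}
D_{\alpha,\beta}=[e_\alpha,f_\beta]-\delta_{\alpha,\beta}\frac{q^{h_\alpha}-\chi_\alpha q^{-h_\alpha}}{q-q^{-1}},\qquad\alpha,\beta\in\Pi^+,
\end{gather}
vanish, cf.~\cite{DC,H1}. Suppose that $V\in\cC$ and $N$ is any graded space with operators $e_\alpha$, $f_\alpha$ of weights $\alpha$, $-\alpha$. A direct calculation with \eqref{coproduct} shows that
\begin{gather}\label{defect-tensor}
D_{\alpha,\beta}\ \text{ acts on } V\otimes N\text{ as }\ q^{-h_\beta}\otimes D_{\alpha,\beta}.
\end{gather}
Therefore $\chi$-modules form a module category over $\cC$.

If $\chi_\alpha=k_\alpha^{-2}\ne0$ for all $\alpha$, then the operators $k_\alpha e_\alpha$, $f_\alpha$, $k_\alpha q^{h_\alpha}$ satisfy the relations of $U_q(\g)$. In this way ordinary Verma modules give $\chi$-modules $M_\lambda$, $\lambda\in P$, freely generated over $U_q(\g_-)$ by a singular vector of weight $\lambda$. The action is polynomial in $\chi$, so $M_\lambda$ is defined for all $\chi$. It carries the Shapovalov form relative to the anti-involution $e_\alpha\leftrightarrow f_\alpha$, and the quotient $L_\lambda$ by the kernel of the form is irreducible.

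For $\beta=\sum n_\alpha\alpha\in\R^+$ put $y_\beta(\lambda)=q^{-2(\lambda+\rho,\beta)}\prod\chi_\alpha^{n_\alpha}$. The determinant of the form on $M_\lambda[\lambda-\gamma]$ equals
\begin{gather}\label{det}
\prod_{\beta\in\R^+}\prod_{n\geqslant1}\bigl(1-y_\beta(\lambda)q^{n(\beta,\beta)}\bigr)^{\p(\gamma-n\beta)},
\end{gather}
up to a non-zero factor independent of $\chi$. This is the formula of \cite[Proposition~1.9]{DCK} after rescaling the $e_\alpha$. The powers of $k_\alpha$ cancel because $\sum_{\beta,n}\p(\gamma-n\beta)\beta=\p(\gamma)\gamma$.

The next two statements adapt classical arguments of \cite{J1,KK}.

\begin{Lemma}\label{linkage}
If $y_\beta(\lambda)q^{n(\beta,\beta)}=1$ for some $\beta\in\R^+$ and $n\geqslant1$, then $M_{\lambda-n\beta}$ embeds in $M_\lambda$. Every composition factor of the maximal proper submodule of $M_\lambda$ is a composition factor of one of these modules $M_{\lambda-n\beta}$.
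\end{Lemma}

\begin{proof}
For fixed $\lambda$, the equation defines a hypersurface in the space of $\chi$. It is irreducible because $\beta$ is primitive in the root lattice. At its generic point, \eqref{det} vanishes for $\gamma=n\beta$ and for no smaller $\gamma$, so $M_\lambda$ has a singular vector of weight $\lambda-n\beta$. Existence of such a vector is a closed condition on $\chi$. The vector generates a copy of $M_{\lambda-n\beta}$, since $U_q(\g_-)$ has no zero divisors.

Under the deformation $\chi\mapsto(1+\varepsilon)\chi$, each vanishing bracket in \eqref{det} acquires a simple zero at $\varepsilon=0$. Hence the characters of the proper terms of the Jantzen filtration add up to $\sum\ch M_{\lambda-n\beta}$. The first of those terms is the maximal proper submodule.
\end{proof}

Now let $t\in\cT_K$ be finite on $\R^+$. We relate $t$ and $\chi$ by
\begin{gather}\label{chi}
\chi_\alpha=t(\alpha)q^{2(\rho-\rho_K,\alpha)},\qquad\text{so that}\qquad
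y_\beta(\lambda)=t(\beta)q^{-2(\lambda+\rho_K,\beta)}.
\end{gather}
Denote by $\cO_t$ the category of finite direct sums of the $\chi$-modules $L_\lambda$ with $\lambda\in P_K^+$.

\begin{Proposition}\label{Ot}
The category $\cO_t$ is stable under tensor product with $\cC$ and is of type $G/K$. For $\lambda\in P_K^+$ one has
\begin{gather}\label{character}
\ch L_\lambda=\sum_{w\in W_K}(-1)^w\ch M_{w\cdot\lambda}.
\end{gather}
\end{Proposition}

\begin{proof}
For any $\lambda\in P$, the conditions \eqref{regular} say that a bracket in \eqref{det} vanishes exactly when $\beta\in\R_K^+$ and $\lambda-n\beta=s_\beta\cdot\lambda$. By Lemma~\ref{linkage} and induction along the finite orbit $W_K\cdot\lambda$, all composition factors of $M_\lambda$ have their highest weights in this orbit. So for $\lambda\in P_K^+$ we can write $\ch L_\lambda=\sum_w c_w\ch M_{w\cdot\lambda}$ with $c_1=1$.

Let $s$ be a simple reflection of $W_K$. Choose $\lambda'\in P$ such that $\lambda'+\rho_K$ is $K$-dominant with stabilizer $\{1,s\}$, and let $V\in\cC$ be irreducible with extremal weight $\lambda'-\lambda$. Since $\lambda+\rho_K$ is strictly $K$-dominant, we have $|w'\cdot\lambda'-w\cdot\lambda|\geqslant|\lambda'-\lambda|$ for $w,w'\in W_K$, with equality only if $w'\cdot\lambda'=w\cdot\lambda'$. Consider the operation that multiplies a character by $\ch V$ and retains the terms with highest weights in $W_K\cdot\lambda'$. By the inequality, it sends $\ch M_{w\cdot\lambda}$ to $\ch M_{w\cdot\lambda'}$, so it kills the character of $M_\lambda/M_{s\cdot\lambda}$. It also takes irreducible characters to non-negative sums of irreducible characters. Therefore it kills $\ch L_\lambda$. This means $c_{ws}=-c_w$ and proves \eqref{character}.

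It follows from \eqref{character} that the composition factors of $V\otimes L_\lambda$, for any $V\in\cC$, are the $L_{\lambda'}$ with $\lambda'\in P_K^+$, taken with the multiplicities \eqref{fusion}. We are left to split an extension $0\to L_{\lambda'}\to N\to L_{\lambda''}\to0$ with $\lambda',\lambda''\in P_K^+$. Passing to the contravariant dual if necessary, assume that $\lambda'$ is not strictly higher than $\lambda''$. Then the highest vector of $L_{\lambda''}$ lifts to a singular vector of $N$. It generates an irreducible submodule, because $W_K\cdot\lambda''$ meets $P_K^+$ only in $\lambda''$.
\end{proof}

\section{Extremal vectors in a module category}

From now on $\cM$ is an arbitrary category of type $G/K$. In this section we realize its objects as Borel modules.

\begin{Lemma}\label{cartan}
There are non-zero morphisms $x_\nu=x_\nu^\lambda\colon X_{\lambda+\nu}\to V_\nu\otimes X_\lambda$, for $\lambda\in P_K^+$ and $\nu\in P^+$, such that
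\begin{gather}\label{coherence}
(1\otimes x_\nu^\lambda)\,x_{\nu'}^{\lambda+\nu}=(j\otimes1)\,x_{\nu'+\nu}^\lambda.
\end{gather}
\end{Lemma}

\begin{proof}
Each $x_\nu^\lambda$ is unique up to a scalar and is a split monomorphism. So the left-hand side of \eqref{coherence} is non-zero. It factors through $j\otimes1$, because the other summands of $V_{\nu'}\otimes V_\nu$ have lower highest weights. Thus \eqref{coherence} holds up to non-zero scalars. As $j$ is coassociative, these scalars form a $2$-cocycle on the nerve of the poset $P_K^+$ ordered by $\lambda\leqslant\lambda+\nu$, $\nu\in P^+$. This poset is directed, so its nerve is contractible, and the cocycle is removed by rescaling.
\end{proof}

Given a module functor $\Omega$ on $\cM$, we identify $\Omega(V\otimes Y)$ with $V\otimes\Omega(Y)$ and write $h(z)$ for $\Omega(h)z$.

\begin{Proposition}\label{Omega}
There are a module functor $\Omega$ from $\cM$ to Borel modules and singular vectors $1_\lambda$ of weight $\lambda$ in $Z_\lambda=\Omega(X_\lambda)$ with the following properties.
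\begin{enumerate}\itemsep=0pt
\item[$i)$] $x_\nu(1_{\lambda+\nu})=v_\nu\otimes1_\lambda$.
\item[$ii)$] For $Y\in\cM$ and $\mu+\nu\in P_K^+$, the map $\Hom(X_{\mu+\nu},V_\nu\otimes Y)\to\Omega(Y)[\mu]$ that sends $h$ to the leading coefficient of $h(1_{\mu+\nu})$ is injective. Every vector of $\Omega(Y)[\mu]$ is in its image for large $\nu$.
\item[$iii)$] $\dim Z_\lambda[\mu]=\sum_{w\in W_K}(-1)^w\p(w\cdot\lambda-\mu)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\mathcal B$ be the category whose objects are the pairs $(V,\lambda)\in\cC\times P_K^+$, regarded as Borel modules $V\otimes\C_\lambda$, with all Borel homomorphisms between them. By duality, a homomorphism $\phi\colon V\otimes\C_{\lambda+\nu}\to V'\otimes\C_\lambda$ is a singular vector of weight $\nu$ in a module from $\cC$. So $\phi=0$ unless $\nu\in P^+$, in which case $\phi(v\otimes1)=\psi(v\otimes v_\nu)\otimes1$ for a unique morphism $\psi\colon V\otimes V_\nu\to V'$ of $\cC$. Put
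\[
\Phi(V\otimes\C_\lambda)=V\otimes X_\lambda,\qquad\Phi(\phi)=(\psi\otimes1)(1\otimes x_\nu^\lambda).
\]
By \eqref{coherence}, $\Phi\colon\mathcal B\to\cM$ is a module functor.

Define $\Omega(Y)$ as the span of bilinear symbols $[g,m]$, where $N\in\mathcal B$, $g\in\Hom(\Phi N,Y)$ and $m\in N$, modulo the relations $[g\,\Phi(\phi),m]=[g,\phi(m)]$. It is a Borel module through the action on $m$. The maps
\[
V\otimes\Omega(Y)\to\Omega(V\otimes Y),\qquad v\otimes[g,m]\mapsto[1\otimes g,v\otimes m],
\]
are natural, associative and unital. As $\cC$ is rigid, they are invertible, the inverse being the composition
\[
\Omega(V\otimes Y)\to V\otimes V^*\otimes\Omega(V\otimes Y)\to V\otimes\Omega(V^*\otimes V\otimes Y)\to V\otimes\Omega(Y).
\]
Thus $\Omega$ is a module functor. The vectors $1_\lambda=[\mathrm{id}_{X_\lambda},1]$ satisfy (i).

Put $N_{\mu,\nu}=V_\nu^*\otimes\C_{\mu+\nu}$. By Lemma~\ref{leading}(i), these modules form an inverse system of surjections, and $N[\mu]=\varinjlim_\nu\Hom(N_{\mu,\nu},N)$ naturally in a finite-dimensional Borel module $N$. Substituting this in the definition of $\Omega$ gives
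\begin{gather}\label{limit}
\Omega(Y)[\mu]=\varinjlim_\nu\Hom(\Phi N_{\mu,\nu},Y)=\varinjlim_\nu\Hom(X_{\mu+\nu},V_\nu\otimes Y).
\end{gather}
Here $g\colon\Phi N_{\mu,\nu}\to Y$ goes to $[g,v_\nu^*\otimes1]$. This is the leading coefficient of $h(1_{\mu+\nu})$ for the morphism $h$ adjoint to $g$.

To prove (ii), it suffices to show that $\Phi$ takes any surjection $\phi\colon N\to V\otimes\C_\lambda$ to an epimorphism. Let $\epsilon_\nu\colon N_{\lambda,\nu}\to\C_\lambda$ be the natural surjection. The morphism $\Phi(\epsilon_\nu)$ is adjoint to $x_\nu^\lambda$. It is therefore non-zero and is a split epimorphism onto the simple object $X_\lambda$. For large $\nu$, homomorphisms from $V\otimes N_{\lambda,\nu}$ to $N$ are the vectors of weight $\lambda$ in the product of a dual of $V$ with $N$, and the same holds for the target $V\otimes\C_\lambda$. Hence $1\otimes\epsilon_\nu$ factors through $\phi$. Since $\Phi(1\otimes\epsilon_\nu)$ is an epimorphism, so is $\Phi(\phi)$.

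Finally, (iii) follows from (ii) and \eqref{fusion}, as $\dim V_\nu[\mu+\nu-w\cdot\lambda]=\p(w\cdot\lambda-\mu)$ for large $\nu$.
\end{proof}

Note that the weights of $Z_\lambda$ are $\preceq\lambda$ and that $Z_\lambda[\lambda]=\C1_\lambda$. By the case $\nu=0$ of (ii), a morphism $h\colon X_\lambda\to Y$ is determined by $h(1_\lambda)$.

\section{Negative generators}

Fix $\alpha\in\Pi^+$. By Proposition~\ref{Omega}(iii), the space $Z_\lambda[\lambda-\alpha]$ is a line for all $\lambda\in\rho+P_K^+$.

\begin{Lemma}\label{constants}
There are scalars $a_\alpha$, $b_\alpha$ and basis vectors $z_\lambda\in Z_\lambda[\lambda-\alpha]$, $\lambda\in\rho+P_K^+$, such that
\begin{gather}
x_\nu(z_{\lambda+\nu})=q^{-(\nu,\alpha)}v_\nu\otimes z_\lambda+b_\alpha f_\alpha v_\nu\otimes1_\lambda,\label{xz}\\
e_\alpha z_\lambda=\frac{b_\alpha q^{(\lambda,\alpha)}-a_\alpha q^{-(\lambda,\alpha)}}{q-q^{-1}}\,1_\lambda.\label{ez}
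\end{gather}
If $\alpha\in\R_K$, then $b_\alpha\ne0$.
\end{Lemma}

\begin{proof}
Start with any basis vectors and write
\[
x_\nu(z_{\lambda+\nu})=A(\nu,\lambda)\,v_\nu\otimes z_\lambda+B(\nu,\lambda)\,f_\alpha v_\nu\otimes1_\lambda,
\]
where the second term is present if $(\nu,\alpha)>0$. This vector is non-zero, since $x_\nu$ splits. Suppose $A(\nu,\lambda)=0$ and apply $1\otimes x_\rho^{\lambda-\rho}$. By \eqref{coherence}, the non-zero vector $f_\alpha v_\nu\otimes v_\rho$ lies in the image of $j$. That is impossible, because the relevant weight space of the image is spanned by $f_\alpha v_\nu\otimes v_\rho+q^{-(\nu,\alpha)}v_\nu\otimes f_\alpha v_\rho$. Thus $A$ never vanishes.

Evaluate \eqref{coherence} on $z_{\lambda+\nu+\nu'}$. The coefficient of $v_{\nu'}\otimes v_\nu$ shows that $A$ is a $1$-cocycle on the directed poset $\rho+P_K^+$. So we can rescale the $z_\lambda$ to make $A(\nu,\lambda)=q^{-(\nu,\alpha)}$. The other two coefficients then give
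\[
B(\nu+\nu',\lambda)=B(\nu,\lambda)\ \text{ if }(\nu,\alpha)>0,\qquad
B(\nu+\nu',\lambda)=B(\nu',\lambda+\nu)\ \text{ if }(\nu',\alpha)>0.
\]
Hence $B$ is a constant $b_\alpha$, which proves \eqref{xz}.

Write $e_\alpha z_\lambda=c(\lambda)1_\lambda$. Applying $e_\alpha$ to \eqref{xz} we get
\[
c(\lambda+\nu)=q^{-(\nu,\alpha)}c(\lambda)+b_\alpha q^{(\lambda,\alpha)}\frac{q^{(\nu,\alpha)}-q^{-(\nu,\alpha)}}{q-q^{-1}}.
\]
This says that $b_\alpha q^{2(\lambda,\alpha)}-(q-q^{-1})q^{(\lambda,\alpha)}c(\lambda)$ is a constant $a_\alpha$, which proves \eqref{ez}.

If $\alpha\in\R_K$, then $Z_0[-\alpha]=0$ by Proposition~\ref{Omega}(iii). So $x_{2\rho}^0(z_{2\rho})$ is a non-zero multiple of $f_\alpha v_{2\rho}\otimes1_0$. Its image under $j\otimes1$ involves $f_\alpha v_\rho\otimes v_\rho\otimes1_0$ with a non-zero coefficient. By \eqref{coherence} and \eqref{xz}, that coefficient is $b_\alpha$.
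\end{proof}

For the rest of this section we assume that $b_\alpha\ne0$ for all $\alpha\in\Pi^+$. We rescale the $z_\lambda$ so that $b_\alpha=1$ and put $\chi_\alpha=a_\alpha$.

\begin{Proposition}\label{lift}
The functor $\Omega$ lifts to a module functor from $\cM$ to $\chi$-modules. For fixed $\gamma\in\Gamma_+$ and deep $\lambda$, the space $Z_\lambda[\lambda-\gamma]$ lies in $U_q(\g_-)1_\lambda$.
\end{Proposition}

\begin{proof}
Present $m\in\Omega(Y)[\mu]$ as the leading coefficient of $h(1_\lambda)$ for some $h\colon X_\lambda\to V_\nu\otimes Y$ with $\lambda=\mu+\nu\in\rho+P_K^+$. Define
\[
f_\alpha m=q^{(\nu,\alpha)}(v_\nu^*\otimes1)\,h(z_\lambda).
\]
If $\nu$ is replaced with $\nu'+\nu$, then $h$ is replaced with the component of $(1\otimes h)x_{\nu'}$ in $V_{\nu'+\nu}\otimes Y$. By \eqref{xz}, this does not affect $f_\alpha m$. So $f_\alpha$ is a well defined operator on $\Omega(Y)$, natural in $Y$.

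For any $V\in\cC$ and $h\colon X_\lambda\to V\otimes Y$ with $\lambda\in\rho+P_K^+$, consider the vector
\[
r(h)=h(z_\lambda)-\Delta(f_\alpha)h(1_\lambda)\in V\otimes\Omega(Y).
\]
We claim that it is zero. If $V$ is irreducible, its leading coefficient vanishes by the definition of $f_\alpha$. In general, put $h'=(1\otimes h)x_\nu$. Then \eqref{xz} and \eqref{coproduct} give
\[
r(h')=q^{-(\nu,\alpha)}v_\nu\otimes r(h).
\]
For any morphism $\psi\colon V_\nu\otimes V\to V_{\nu'}$, the vector $(\psi\otimes1)r(h')=r\bigl((\psi\otimes1)h'\bigr)$ has zero leading coefficient. Now Lemma~\ref{leading}(ii) yields $r(h)=0$.

Apply the claim to the morphisms $X_\lambda\to(V_\nu\otimes V)\otimes Y$ and take the coefficient of $v_\nu$. It follows that $f_\alpha$ acts on $\Omega(V\otimes Y)=V\otimes\Omega(Y)$ through $\Delta$. With $V=\C$ the claim gives $z_\lambda=f_\alpha1_\lambda$.

Fix $\gamma$, then a large $\nu$, and let $\lambda$ be deep. Compose $x_\nu\colon Z_\lambda\to V_\nu\otimes Z_{\lambda-\nu}$ with the projection to $V_\nu\otimes1_{\lambda-\nu}$. The resulting map $Z_\lambda\to V_\nu$ commutes with all $f_\alpha$ and sends $1_\lambda$ to $v_\nu$. Both $Z_\lambda[\lambda-\gamma]$ and $V_\nu[\nu-\gamma]$ have dimension $\p(\gamma)$. So the map is an isomorphism between them, and $Z_\lambda[\lambda-\gamma]$ is spanned by monomials in the $f_\alpha$ applied to $1_\lambda$.

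It remains to check the relations. Let $S$ be either an operator \eqref{defect} or a Serre polynomial in the $f_\alpha$. It is natural in $Y$. It kills $1_\lambda$ for deep $\lambda\in\rho+P_K^+$, by \eqref{ez} and weight reasons in the first case and by the previous paragraph in the second. It acts on $V\otimes\Omega(Y)$ as $k\otimes S$, where $k$ is a product of operators $q^{-h_\alpha}$. That is \eqref{defect-tensor} in the first case and skew-primitivity of the Serre polynomials in the second. Hence $(k\otimes S)h(1_\lambda)=0$ for all $h\colon X_\lambda\to V_\nu\otimes Y$. Taking leading coefficients for large $\nu$, we get $S=0$ on $\Omega(Y)$.
\end{proof}

\begin{Lemma}\label{nondeg}
For fixed $\gamma$ and deep $\lambda$, the determinant \eqref{det} is not zero.
\end{Lemma}

\begin{proof}
By Proposition~\ref{lift} and a dimension count, the homomorphism $M_\lambda\to Z_\lambda$ is bijective in the weights $\succeq\lambda-\gamma$. So it suffices to show that, for fixed $\gamma\ne0$ and deep $\lambda$, there is no singular vector $0\ne u\in Z_\lambda[\lambda-\gamma]$.

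Fix a large $\nu$ before choosing $\lambda$, and put $\lambda'=\lambda-\gamma+\nu$. By \eqref{deep}, the space $\Hom(X_{\lambda'},V_\nu\otimes X_\lambda)$ has dimension $\p(\gamma)=\dim Z_\lambda[\lambda-\gamma]$. So it contains a morphism $h$ for which $u$ is the leading coefficient of $h(1_{\lambda'})$. Then $h(1_{\lambda'})=v_\nu\otimes u$ by Lemma~\ref{leading}(i).

The adjoint morphism $V_\nu^*\otimes X_{\lambda'}\to X_\lambda$ is a split epimorphism. Hence $1_\lambda$ is a sum of vectors $(\xi\otimes1)h(z)$ with $\xi\in V_\nu^*[-\mu]$ and $z\in Z_{\lambda'}[\lambda+\mu]$, where $\mu$ runs over the weights of $V_\nu$. The differences $\lambda'-\lambda-\mu$ lie in a finite set independent of $\lambda$. By Proposition~\ref{lift}, each $z$ is in $U_q(\g_-)1_{\lambda'}$, so $h(z)\in V_\nu\otimes U_q(\g_-)u$. Thus $1_\lambda\in U_q(\g_-)u$, which is absurd.
\end{proof}

\begin{Proposition}\label{reconstruction}
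The multiplicative function $t$ related to $\chi$ by \eqref{chi} belongs to $\cT_K$, and $\Omega$ is an equivalence of $\cM$ with $\cO_t$.
\end{Proposition}

\begin{proof}
Let $\beta$ be a simple root of $\R_K^+$. Choose $\lambda\in P_K^+$ with $(\lambda,\beta)=0$ and with $|(\lambda,\beta')|$ big for all roots $\beta'\ne\pm\beta$. Then $\dim Z_\lambda[\lambda-\beta]=\p(\beta)-1$. Since $L_\lambda$ is a subquotient of $Z_\lambda$, the determinant \eqref{det} vanishes for $\gamma=\beta$. The brackets attached to $\beta'\ne\beta$ are non-zero, because $q$ is not a root of unity. So $1=y_\beta(\lambda)q^{(\beta,\beta)}=t(\beta)$. Thus $t=1$ on $\R_K$.

It follows that $t$ is $W_K$-invariant. The set of roots $\beta\notin\R_K$ that violate \eqref{regular} is therefore stable under $W_K$ and under change of sign. Suppose it is not empty. The hyperplane orthogonal to such a root meets the interior of some Weyl chamber of $K$. So the set contains a positive root $\beta$ orthogonal to a strictly $K$-dominant weight $\mu\in P$. As $(P,\beta^\vee)=\Z$, there is $\lambda\in P$ with $y_\beta(\lambda)q^{(\beta,\beta)}=1$. Adding a multiple of $\mu$ makes $\lambda$ deep, in contradiction with Lemma~\ref{nondeg}. Hence $t\in\cT_K$.

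Now $Z_\lambda$ and its subquotient $L_\lambda$ have equal characters, by Propositions~\ref{Omega}(iii) and~\ref{Ot}. So $Z_\lambda\simeq L_\lambda$. A module functor between semi-simple categories that induces a bijection on simple objects is an equivalence.
\end{proof}

\section{Choice of positive roots}

The assumption $b_\alpha\ne0$ may fail, see Example~\ref{torus}. We will show that it holds for $\cM^w$ with a suitable adapted $w$. To that end we express $a_\alpha/b_\alpha$ in terms that do not refer to positive roots.

In this section $\lambda$ is deep. If $\mu$ is an extremal weight of an irreducible module $V'\in\cC$, then by \eqref{deep} there is a non-zero morphism $X_{\lambda+\mu}\to V'\otimes X_\lambda$, unique up to a scalar. Given extremal weights $\mu_i$ of irreducible modules $V'_i$, denote by
\[
[\mu_1,\dots,\mu_k]\colon X_{\lambda+\mu_1+\dots+\mu_k}\to V'_1\otimes\dots\otimes V'_k\otimes X_\lambda
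\]
the composition of such morphisms. It is non-zero and is defined up to a scalar.

Put $V=V_\rho$, and let $\pi$ be the invariant projector of $V\otimes V$ with kernel $V_{2\rho}$. An \emph{edge} is a pair $(\mu,\mu')=(w\rho,ws_\alpha\rho)$ with $w\in W$ and $\alpha\in\Pi^+$. Its \emph{direction} is the root $\beta=\mu-\mu'=w\alpha$. The weight $\mu+\mu'$ has multiplicity two in $V\otimes V$ and multiplicity one in $V_{2\rho}$. So the space $\Hom(X_{\lambda+\mu+\mu'},V\otimes V\otimes X_\lambda)$ has the basis $[\mu,\mu']$, $[\mu',\mu]$, and $\pi$ acts on it with rank one. Let $d(\mu,\mu';\lambda)$ be the diagonal entry of $(q_\beta+q_\beta^{-1})\pi$ at $[\mu,\mu']$. Then
\begin{gather}\label{trace}
d(\mu,\mu';\lambda)+d(\mu',\mu;\lambda)=q_\beta+q_\beta^{-1}.
\end{gather}
The number $d(\mu,\mu';\lambda)$ for $\cM^w$ equals the number $d(w\mu,w\mu';w\lambda)$ for $\cM$.

Introduce the invertible fractional linear function
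\[
F_\beta(y)=\frac{q_\beta^{-1}-q_\beta y}{1-y},\qquad F_\beta(\infty)=q_\beta.
\]

\begin{Lemma}\label{6j}
For $\alpha\in\Pi^+$, the scalars $a_\alpha$ and $b_\alpha$ are not both zero, and
\[
d(\rho,\rho-\alpha;\lambda)=F_\alpha\Bigl(\frac{a_\alpha}{b_\alpha}\,q^{-2(\lambda+\rho,\alpha)}\Bigr).
\]
\end{Lemma}

\begin{proof}
Put $v=v_\rho$ and $v'=f_\alpha v_\rho$. By Proposition~\ref{Omega}(ii), we can normalize the morphism $X_{\lambda+\rho-\alpha}\to V\otimes X_\lambda$ so that it sends $1_{\lambda+\rho-\alpha}$ to $v\otimes z_\lambda+g(\lambda)v'\otimes1_\lambda$. This vector is singular, so \eqref{ez} gives
\[
g(\lambda)=\frac{a_\alpha q^{-2(\lambda,\alpha)}-b_\alpha}{q_\alpha-q_\alpha^{-1}}.
\]
By \eqref{xz}, the morphisms $[\rho,\rho-\alpha]$ and $[\rho-\alpha,\rho]$ send $1_{\lambda+2\rho-\alpha}$ to
\begin{align*}
u_1&=v\otimes v\otimes z_\lambda+g(\lambda)\,v\otimes v'\otimes1_\lambda,\\
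u_2&=q_\alpha^{-1}v\otimes v\otimes z_\lambda+b_\alpha\,v\otimes v'\otimes1_\lambda+g(\lambda+\rho)\,v'\otimes v\otimes1_\lambda.
\end{align*}
Since $b_\alpha-q_\alpha^{-1}g(\lambda)=-q_\alpha g(\lambda+\rho)$, we have
\[
q_\alpha^{-1}u_1-u_2=g(\lambda+\rho)\,u\otimes1_\lambda,\qquad u=q_\alpha v\otimes v'-v'\otimes v.
\]
The vectors $u_1$ and $u_2$ are independent, so $g(\lambda+\rho)\ne0$. The projector $\pi$ fixes the singular vector $u$ and kills $v\otimes v$ and $v'\otimes v+q_\alpha^{-1}v\otimes v'$. Therefore
\[
(q_\alpha+q_\alpha^{-1})\pi u_1=g(\lambda)\,u\otimes1_\lambda=\frac{g(\lambda)}{g(\lambda+\rho)}\bigl(q_\alpha^{-1}u_1-u_2\bigr).
\]
The diagonal entry is $q_\alpha^{-1}g(\lambda)/g(\lambda+\rho)$, as required.
\end{proof}

The next lemma compares opposite edges of a two-dimensional face of the convex hull of $W\rho$. It holds because representations of the corresponding Levi subgroup have duals.

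\begin{Lemma}\label{opposite}
Let $(\mu,\mu')=(w\rho,ws_\alpha\rho)$ be an edge, $J\subset\Pi^+$ a two-element subset containing $\alpha$, and $w_J$ the longest element of its Weyl group. Put $\eta=w(\rho+w_J\rho)$. Then $(\eta-\mu',\eta-\mu)=(ws_\alpha w_J\rho,ww_J\rho)$ is an edge of the same direction, and
\[
d(\mu,\mu';\lambda)=d(\eta-\mu',\eta-\mu;\lambda+\mu+\mu').
\]
\end{Lemma}

\begin{proof}
The weight $\rho+w_J\rho$ is dominant and orthogonal to $J$, which gives the first assertion. Put $E=V_{\rho+w_J\rho}$. Let $\mathfrak l$ be the Levi subalgebra with simple roots $J$, and let $\ell$ be the linear function on weights equal to $0$ on $J$ and to $1$ on $\Pi^+\setminus J$. For $N\in\cC$ denote by $N^\circ$ the sum of its weight spaces with the maximal value of $\ell$. Call this value the level of $N$. Note that $(N\otimes N')^\circ=N^\circ\otimes N'^\circ$. We use two facts about modules $N$ and $N'$ of the same level $n$.

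First, every $U_q(\mathfrak l)$-homomorphism $N^\circ\to N'^\circ$ extends to a morphism $N\to N'$. Indeed, $V_\nu^\circ$ is the irreducible $U_q(\mathfrak l)$-module of highest weight $\nu$.

Second, two morphisms $N\to N'$ that agree on $N^\circ$ act equally on $\Hom(X_{\lambda+\xi},N\otimes X_\lambda)$ whenever $\ell(w^{-1}\xi)=n$. Indeed, $w^{-1}\xi$ is not a weight of the image of their difference. Then neither is $\xi$, and \eqref{deep} applies.

The module $E^\circ$ is one-dimensional, and $V^\circ$ is isomorphic to its own dual twisted by $E^\circ$. The modules $E$ and $V\otimes V$ have the same level. So there are morphisms $\epsilon\colon V\otimes V\to E$ and $\iota\colon E\to V\otimes V$ that restrict to a non-degenerate pairing and copairing on $V^\circ$. Consequently,
\[
\sigma=(1\otimes\epsilon)(\iota\otimes1)\colon E\otimes V\to V\otimes E
\]
is invertible on $E^\circ\otimes V^\circ$. Let $\xi$ be $\mu$ or $\mu'$. The weight $\eta+\xi$ has multiplicity one in $V\otimes E$, so the two facts imply that $\sigma[\eta,\xi]$ is a non-zero multiple of $[\xi,\eta]$.

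The only weight $\zeta$ of $E$ with maximal $\ell(w^{-1}\zeta)$ is $\eta$. Hence
\begin{gather}\label{vanishing}
\epsilon[\eta-\mu,\mu']=0=\epsilon[\eta-\mu',\mu].
\end{gather}
Expand $\iota[\eta]$ over the simple objects lying between its two factors $V$. For the same reason, the only term that can contribute to $\sigma[\eta,\xi]$ is a multiple of $[\xi,\eta-\xi]$. Therefore $\epsilon[\eta-\xi,\xi]$ is a non-zero multiple of $[\eta]$.

Now put
\[
\epsilon_2=(\epsilon\otimes1)(1\otimes\sigma)(1\otimes\epsilon\otimes1)\colon V^{\otimes4}\to E\otimes E,\qquad h=[\eta-\mu',\eta-\mu,\mu,\mu'].
\]
By the above, $\epsilon_2h\ne0$. By \eqref{vanishing}, $\epsilon_2$ kills the two morphisms obtained from $h$ by swapping either its first two or its last two entries. Thus
\[
\epsilon_2(\pi\otimes1)h=\frac{d(\eta-\mu',\eta-\mu;\lambda+\mu+\mu')}{q_\alpha+q_\alpha^{-1}}\,\epsilon_2h,\qquad
\epsilon_2(1\otimes\pi)h=\frac{d(\mu,\mu';\lambda)}{q_\alpha+q_\alpha^{-1}}\,\epsilon_2h.
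\]
On the other hand, $\epsilon_2$ restricts to an invariant pairing of $V^\circ\otimes V^\circ$ with itself, with values in $E^\circ\otimes E^\circ$. The summand $V_{2\rho}^\circ$ has multiplicity one and is isomorphic to its dual twisted by $E^\circ\otimes E^\circ$. So it is orthogonal to the other summands, on both sides. Hence $\epsilon_2(\pi\otimes1)$ and $\epsilon_2(1\otimes\pi)$ agree on $(V^\circ)^{\otimes4}$, and they agree on $h$ by the second fact.
\end{proof}

\begin{Proposition}\label{chamber}
There is an adapted $w\in W$ such that all the scalars $b_\alpha$ of $\cM^w$ are non-zero.
\end{Proposition}

\begin{proof}
Let $\Sigma$ be the set of roots $\beta$ such that some edge of direction $\beta$ has $d(\mu,\mu';\lambda)=q_\beta$ for all deep $\lambda$. The edges of direction $\beta$ correspond to the regions cut out in the hyperplane $\beta^\perp$ by the other root hyperplanes. Adjacent regions correspond to pairs of edges as in Lemma~\ref{opposite}. So for $\beta\in\Sigma$ the equality holds for every edge of direction $\beta$. By \eqref{trace} and $q_\beta\ne q_\beta^{-1}$, the sets $\Sigma$ and $-\Sigma$ are disjoint.

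Choose an adapted $w$ for which $\Sigma\cap w\R^+$ has the least number of elements. Suppose that $b_\alpha=0$ for $\cM^w$. Then $w\alpha\in\Sigma$ by Lemma~\ref{6j}, and $w\alpha\notin\R_K$ by Lemma~\ref{constants}. The system $ws_\alpha\R^+$ is obtained from $w\R^+$ by replacing $w\alpha$ with $-w\alpha$. It still contains $\R_K^+$ and has fewer roots in $\Sigma$, which is a contradiction.
\end{proof}

\section{Classification}

We are left to tell the categories $\cO_t$ apart. For that we compute their $6j$-symbols along all edges.

\begin{Lemma}\label{invariants}
Let $t\in\cT_K$ be finite on $\R^+$. In the category $\cO_t$, for an edge $(\mu,\mu')$ of direction $\beta$ and deep $\lambda$,
\begin{gather}\label{parameter}
d(\mu,\mu';\lambda)=F_\beta\bigl(t(\beta)q^{-2(\lambda+\rho_K,\beta)}\bigr).
\end{gather}
\end{Lemma}

\begin{proof}
First let $K=G$, so that $t=1$ and $\cO_t=\cC$. Let $\check R$ be the standard braiding, whose twist acts on $V_\nu$ by $q^{(\nu,\nu+2\rho)}$. On $\Hom(V_{\lambda+\mu+\mu'},V\otimes V\otimes V_\lambda)$ consider the operators
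\[
S=q^{-(\rho,\rho)}q_\beta\,\check R_{V,V}\otimes1=q_\beta-(q_\beta+q_\beta^{-1})\pi,\qquad
Y_1=1\otimes\check R^2_{V,V_\lambda},\qquad Y_2=SY_1S.
\]
The operator $Y_2$ equals $q^{-2(\rho,\rho)}q_\beta^2\check R^2_{V,V\otimes V_\lambda}$. So $Y_1$ and $Y_2$ are diagonal in the basis $[\mu,\mu']$, $[\mu',\mu]$. Computing with the twist and using $(\mu,\mu')=(\rho,\rho)-(\beta,\beta)/2$, we find that $Y_1Y_2^{-1}$ acts on $[\mu,\mu']$ by $y=q^{-2(\lambda+\rho,\beta)}$. The relation $SY_1=Y_2S^{-1}=Y_2(S-q_\beta+q_\beta^{-1})$ shows that the diagonal entry $q_\beta-d$ of $S$ equals $(q_\beta-q_\beta^{-1})/(1-y)$. That is \eqref{parameter}.

In general, $d$ is computed from the weight spaces of $L_\lambda$, $L_{\lambda+\mu}$, $L_{\lambda+\mu'}$ that lie within a fixed distance from the highest weight. For deep $\lambda$ they coincide with those of the Verma modules, by \eqref{character}. Whenever the Shapovalov forms are non-degenerate in this range, a singular vector in $V\otimes M_\lambda$ is recovered from its coefficient of the highest vector of $M_\lambda$ by inverting the form. Hence $d$ is the value of a rational function of the variables $y_\alpha(\lambda)$, $\alpha\in\Pi^+$, that does not depend on $K$ or $t$ and is regular at such points. The points arising from $K=G$ are Zariski dense, because $q$ is not a root of unity. So this function is $F_\beta(y_\beta(\lambda))$, where $y_{-\beta}=y_\beta^{-1}$. Now use \eqref{chi}.
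\end{proof}

We can now state and prove the classification.

\begin{Theorem}\label{main}
Let $K\subset G$ be a connected reductive subgroup of maximal rank, and let $q$ not be a root of unity. For every category $\cM$ of type $G/K$ there is a unique $t\in\cT_K$ such that \eqref{parameter} holds for all edges and all deep $\lambda$. This assignment is a bijection from the set of equivalence classes of categories of type $G/K$ onto $\cT_K$. For any adapted $w$ such that $t$ is finite on $w\R^+$, the category $\cM^w$ is equivalent to the category of highest weight modules $\cO_{t\circ w}$.
\end{Theorem}

\begin{proof}
By Propositions~\ref{chamber} and~\ref{reconstruction}, $\cM^w\simeq\cO_{t\circ w}$ for some adapted $w$ and some $t\in\cT_K$. Then \eqref{parameter} holds for $\cM$ by Lemma~\ref{invariants}. It determines $t$, because $F_\beta$ is invertible and every root is the direction of an edge.

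Let $w$ be any adapted element such that $t$ is finite on $w\R^+$. Compare \eqref{parameter} with Lemma~\ref{6j} for $\cM^w$. We see that all $b_\alpha$ are non-zero and that the ratios $\chi_\alpha=a_\alpha/b_\alpha$ are related to $t\circ w$ by \eqref{chi}. So $\cM^w\simeq\cO_{t\circ w}$ by Proposition~\ref{reconstruction}. This proves the last assertion and the injectivity of the assignment.

Finally, every $t\in\cT_K$ admits such a $w$, as observed in Section~\ref{prelim}. By Proposition~\ref{Ot} and Lemma~\ref{invariants}, relabelling $\cO_{t\circ w}$ by $w$ gives a category of type $G/K$ with parameter $t$.
\end{proof}

\section{Special cases}

\begin{Corollary}
If $K$ is the centralizer of an element of $T$, then a category of type $G/K$ exists for every $q$ that is not a root of unity.
\end{Corollary}

\begin{proof}
The centralizer is connected, as $G$ is simply connected. The elements with centralizer $K$ form a non-empty open subset of the center of $K$. Elements of finite order are dense in the center, so one of them, say $s$, has centralizer $K$. Put $t(\beta)=\beta(s)$. For $\beta\notin\R_K$ this is a root of unity different from $1$, so it is not an integer power of $q$. Hence $t\in\cT_K$.
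\end{proof}

For a Levi subgroup, $\cT_K$ is the complement of countably many hypersurfaces in a complete variety whose dimension is that of the center of $K$. At the other extreme, the quantizations are rigid.

\begin{Corollary}\label{rigid}
Suppose that $K$ is semi-simple. Then the categories of type $G/K$ are classified by the characters $t$ of the finite group $\Z\R/\Z\R_K$ such that $t(\beta)\ne1$ for every $\beta\in\R\setminus\R_K$ with $(\rho_K,\beta^\vee)\in\Z$.
\end{Corollary}

\begin{proof}
No proper Levi subgroup contains $K$, so a multiplicative function equal to $1$ on $\R_K$ is a character of $\Z\R/\Z\R_K$. Its values are roots of unity. Such a value lies in $q^{2(\rho_K,\beta)+(\beta,\beta)\Z}$ exactly when it equals $1$ and $2(\rho_K,\beta)\in(\beta,\beta)\Z$.
\end{proof}

\begin{Example}
In the following cases $\rho_K\in P$, so the condition of Corollary~\ref{rigid} is that $t(\beta)\ne1$ for all $\beta\notin\R_K$. For the sphere $Spin(2n+1)/Spin(2n)$ with $n\geqslant2$, the group $\Z\R/\Z\R_K$ has order two, and there is exactly one quantization. For $G_2/SL(3)$ it has order three, and there are two. For $F_4/Spin(8)$ and $Sp(6)/SL(2)^3$ it is the Klein four-group, and each of its non-zero elements is represented by a root. Every character is trivial on one of those elements, so these two spaces have no quantization. In particular, the restriction on $q$ cannot be dropped: at $q=1$ the representations of $K$ always form a category with the fusion rules \eqref{fusion}.
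\end{Example}

\begin{Example}\label{torus}
Let $K=T$, and let $\cM$ be the category of finite-dimensional $P$-graded spaces, on which $\cC$ acts by restriction. The morphism $[\rho,\rho-\alpha]$ is the vector $v_\rho\otimes f_\alpha v_\rho$, which gives $d(\rho,\rho-\alpha;\lambda)=q_\alpha$. Thus all $b_\alpha$ vanish, and $t=\infty$ on $\R^+$. The category is realized by Verma modules with $\chi=0$, but only for the opposite system of positive roots. So the boundary of the toric variety and the choice of $w$ are both needed in Theorem~\ref{main}.
\end{Example}

\end{document}
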